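\documentclass[11pt,a4paper]{article}
\usepackage[margin=2.8cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{microtype}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\bg}{\mathbf{g}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\corank}{corank}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\KL}{KL}
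\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Aut}{Aut}

\title{\bfseries Random Matrices with Spread Rows Are Nonsingular\\
at the Optimal Exponential Rate}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Let $M$ be a $d\times d$ random integer matrix with independent rows. Suppose
that, modulo a fixed prime, each row lies in any given subspace of codimension
$c$ with probability at most $e^{-Lc/d}$, where $L/\log d\to\infty$. We prove
that
\[
 \PP(\det M=0)\le e^{-(1-o(1))L}.
\]
The exponent is optimal, and nothing else is assumed about the dependence
between the entries of a row. In particular, if the entries come from a fixed
finite set, and each takes any value with probability at most $\rho$ given the
earlier entries of its row, then $M$ is singular with probability at most
$(\rho+o(1))^d$. This extends Tikhomirov's theorem to arbitrary dependence
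within rows. The same hypothesis gives the optimal exponent for every fixed
corank, and the Cohen--Lenstra law for the cokernel. As an application, random
$k$-th tensor powers of permutation matrices form a basis of their span with
exponentially small failure probability. The proofs count $p$-adic normal
vectors by means of a bound on the number of large Fourier coefficients of an
arbitrary measure, which we derive from the polynomial Freiman--Ruzsa theorem.
\end{abstract}

\smallskip
\noindent\textbf{Keywords.} Singularity probability; dependent entries;
polynomial Freiman--Ruzsa theorem; Cohen--Lenstra distribution; random
permutation matrices.

\smallskip
\noindent\textbf{2020 Mathematics Subject Classification.} 60B20, 15B52, 11B30.

\section{Introduction}
Let $X_1,\ldots,X_d$ be independent random vectors in $\Z^d$, and let $M$ be
the matrix with these rows. When the entries of $M$ are independent, the
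probability that $M$ is singular is governed by the simplest obstructions, such
as a zero column or two equal rows. Jiang~\cite{Jiang}, answering a question of
Kushwaha and Tripathi~\cite{KT}, showed that this is also true when the rows
are the coordinate vectors of random permutation matrices, whose coordinates
are far from independent. His proof rests on inequalities for permanents. We
show that neither independent entries nor special structure is needed: an upper
bound on the probabilities of subspaces is enough.

Fix a prime $p$. We allow the rows to take values in $\Z_p^d\supset\Z^d$, and a
bar denotes reduction modulo $p$. A random vector $X\in\Z_p^d$, or its law, is
\emph{$L$-spread} if
\begin{equation}\label{eq:spread}
 \PP(\bar X\in W)\le\exp\left(-\frac{L\codim W}{d}\right)
 \qquad\text{for every subspace }W\subseteq\F_p^d.
\end{equation}
Ranks are taken over $\Q_p$; for an integer matrix this is the real rank.
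The rows are never assumed to have the same law.

\begin{theorem}[Sharp exponent]\label{thm:main}
For every prime $p$, integer $r\ge1$, and $\eps>0$, there is a constant $K$ with
the following property. If $d\ge K$, $L\ge K\log d$, and the rows of $M$ are
independent and $L$-spread, then
\begin{equation}\label{eq:main}
 \PP(\corank M\ge r)\le e^{-(1-\eps)rL}.
\end{equation}
In particular, $\PP(\det M=0)\le e^{-(1-\eps)L}$.
\end{theorem}

Independent Bernoulli entries of mean $q\le1/2$ give $L$-spread rows with
$e^{-L}=(1-q)^d$, and $r$ given rows vanish with probability $e^{-rL}$. The
exponent in \eqref{eq:main} is therefore optimal. Taking $q=(\log d)/(2d)$
produces a zero row with high probability, so the lower bound on $L$ has the
correct order. One special case of the theorem is that \emph{every} integer
matrix with independent rows that are uniform modulo $2$ is singular with
probability at most $(1/2+o(1))^d$. Another is the following.

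\begin{corollary}[Finite alphabets]\label{cor:alphabet}
Fix a finite set $S\subset\C$ and an integer $r\ge1$. Let $M\in S^{d\times d}$
have independent rows, and suppose that almost surely
\[
 \PP(M_{ij}=a\mid M_{i1},\ldots,M_{i,j-1})\le\rho
 \qquad(i,j\in[d],\ a\in S),
\]
where $\rho=\rho(d)$ satisfies $(1-\rho)d/\log d\to\infty$. Then
$\PP(\corank M\ge r)\le\rho^{(1-o(1))rd}$.
\end{corollary}

The rows in Corollary~\ref{cor:alphabet} may be Markov chains, Ising
configurations with bounded local fields at any positive temperature, or
Santha--Vazirani sources. No mixing condition is imposed.

Theorem~\ref{thm:main} follows from a more precise statement. A weak form of
\eqref{eq:spread} suffices for subspaces of intermediate dimension, and the
bound is then determined by the largest and the smallest subspaces.

\begin{theorem}[Two obstructions]\label{thm:two}
For every prime $p$, integer $r\ge1$, and $\eps>0$, there is a constant $K$ with
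the following property. Let $d\ge K$, and let the rows of $M$ be independent and
$(K\log d)$-spread. Suppose that $\Lambda\ge K\log d$ and that, for every $i$,
\begin{align}
 \PP(\bar X_i\in W)&\le e^{-r\Lambda/d}&&\text{whenever }\codim W=r,
 \label{eq:large}\\
 \PP(\bar X_i\in W)&\le e^{-\Lambda}&&\text{whenever }\dim W\le\eps d.
 \label{eq:small}
\end{align}
Then $\PP(\corank M\ge r)\le e^{-(1-\eps)r\Lambda}$.
\end{theorem}

Wood~\cite[Open Problem~3.10]{WoodICM} asked which ensembles with dependent
entries have Cohen--Lenstra cokernels. Condition \eqref{eq:spread} is
sufficient for this as well.

\begin{theorem}[Cokernels]\label{thm:cok}
Fix a prime $p$ and an integer $s\ge0$. Let $X_1,\ldots,X_{d+s}\in\Z_p^d$ be
independent and $L$-spread, with $L/\log d\to\infty$. For every finite abelian
$p$-group $A$,
\begin{equation}\label{eq:CL}
 \PP\bigl(\Z_p^d/\langle X_1,\ldots,X_{d+s}\rangle\cong A\bigr)
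 \longrightarrow\frac1{|A|^s|\Aut A|}\prod_{i>s}(1-p^{-i}).
\end{equation}
\end{theorem}

We return to permutations. Let $P_\pi$ be the matrix of $\pi\in S_n$, and let
$\cV_{n,k}$ be the lattice generated by the tensor powers $P_\pi^{\otimes k}$.

\begin{theorem}[Tensor powers of permutation matrices]\label{thm:perm}
Fix $k\ge1$, let $d$ be the rank of $\cV_{n,k}$, and let $\pi_1,\pi_2,\ldots$ be
independent and uniform in $S_n$. For some $c_k>0$ and all large $n$, the
matrices $P_{\pi_1}^{\otimes k},\ldots,P_{\pi_d}^{\otimes k}$ are linearly
dependent with probability at most $e^{-c_kn}$. For $k=1$ this probability is
$e^{-(1+o(1))n}$. Moreover, for every prime $p$ and fixed $s\ge0$, the quotient
of $\cV_{n,k}\otimes\Z_p$ by the first $d+s$ samples has the limiting law
\eqref{eq:CL}.
\end{theorem}

For independent signs, Koml\'os~\cite{Komlos} proved that the singularity
probability tends to zero, Kahn, Koml\'os, and Szemer\'edi~\cite{KKS} gave an
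exponential bound, and Tikhomirov~\cite{Tik} found the rate $(1/2+o(1))^d$.
Bourgain, Vu, and Wood~\cite{BVW} obtained $(\sqrt\rho+o(1))^d$ for independent
entries that need not have the same law. For identically distributed entries
from a fixed finite set, exact asymptotics are due to Jain, Sah, and
Sawhney~\cite{JSS} and to Hu, Song, and Wu~\cite{HSW}. Sparse Bernoulli matrices
were treated in~\cite{LT,Huang}, and fixed corank in~\cite{JSSrank}. With
dependence inside the rows, the sharp exponent has been found for particular
models, notably uniform rows of fixed sum~\cite{JSSslice} and permutation
matrices~\cite{Jiang}. Several of these results are more precise than ours in
their own models. In particular, the case $k=1$ of Theorem~\ref{thm:perm}
recovers only the exponent in Jiang's asymptotic $e^{3/2}n^2e^{-n}$. The point
of Theorem~\ref{thm:main} is its hypothesis. The bound \eqref{eq:spread} is the
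elementary estimate of Odlyzko~\cite{Odl}, which in earlier proofs is
supplemented by Littlewood--Offord theory or by Fourier estimates specific to
the model. Here it is the only assumption. For cokernels,
Theorem~\ref{thm:cok} extends, at a fixed prime, Wood's theorem for independent
entries~\cite{Wood}. Gorokhovsky~\cite{Gor} allows dependence within blocks, and
Rajagopal~\cite{Raj} allows columns whose entries become independent after a
change of basis.

As in~\cite{KKS,Tik,FJLS}, the task is to count the vectors $f$ for which
$f\cdot X$ has a large atom at zero. Without independent coordinates, the
characteristic function of $X$ does not factor. We use instead a bound valid for
every measure on $(\Z/m\Z)^d$: up to a factor $e^{\delta d}$, the number of
Fourier coefficients of size at least $\beta$ is at most the index of a subgroup
of measure $\beta^{O(1)}$ (Theorem~\ref{thm:spectrum}). We then reveal the
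$p$-adic digits of $f$ and stop at the first digit where $f\cdot X$ fails to be
equidistributed. The last $j$ digits revealed form a large Fourier coefficient
of a conditional law of $X$ modulo $p^j$. For a large fixed $j$, this happens so
rarely that a union bound succeeds.

The one deep input is the polynomial Freiman--Ruzsa theorem of Gowers, Green,
Manners, and Tao~\cite{GGMT1,GGMT2}. Ben-Sasson, Lovett, and
Ron-Zewi~\cite{BLR} first applied this statement, then a conjecture, to large
spectra, and our selection of a scale in Section~\ref{sec:fourier} is in the
spirit of their argument. The repeated conditioning in
Section~\ref{sec:entropy} is the pinning device of Raghavendra and
Tan~\cite{RT}. We also use Wood's moment theorem~\cite{Wood}, an embedding
theorem of Cassels~\cite{Cassels}, and, for $k=1$ in Theorem~\ref{thm:perm}, an
atom bound from~\cite{Jiang}.

Sections~\ref{sec:entropy} and~\ref{sec:fourier} prove the Fourier bound, and
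Section~\ref{sec:normals} specializes it to spread measures.
Section~\ref{sec:rank} contains the proofs of Theorems~\ref{thm:main}
and~\ref{thm:two} and of Corollary~\ref{cor:alphabet}.
Theorems~\ref{thm:cok} and~\ref{thm:perm} are proved in
Sections~\ref{sec:cok} and~\ref{sec:perm}. We write $\log$ for the natural
logarithm, and $C_m$ for a constant depending only on $m$, which may change
between occurrences.

\section{Entropy and random subgroups}\label{sec:entropy}
In this section $G$ is a finite abelian group with $mG=0$, where $m\ge2$. We
write $H$ for Shannon entropy, $I$ for mutual information, and $\KL(Y\|\nu)$ for
the relative entropy of the law of $Y$ with respect to $\nu$. For $G$-valued
random variables $X,Y$ with independent copies $X',Y'$, the Ruzsa distance is
\[
 \dist[X;Y]=H(X'-Y')-\tfrac12H(X)-\tfrac12H(Y).
\]
We use two known results. The polynomial Freiman--Ruzsa
theorem~\cite[Theorem~1.3]{GGMT2} states that for any $X,Y$ there is a subgroup
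$V\le G$ with
\begin{equation}\label{eq:PFR}
 \dist[X;U_V]\le C_m\dist[X;Y],
\end{equation}
where $U_V$ is uniform on $V$. The entropic Balog--Szemer\'edi--Gowers
lemma~\cite[Lemma~A.2]{GGMT1} states that for any $A,B$ and $Z=A+B$,
\begin{equation}\label{eq:BSG}
 \sum_z\PP(Z=z)\dist\bigl[(A\mid Z=z);(B\mid Z=z)\bigr]
 \le3I(A;B)+2H(Z)-H(A)-H(B).
\end{equation}

\begin{lemma}[Nearly independent summands]\label{lem:triple}
Suppose that $A$, $B$, and $Z=A+B$ have equal entropies. There is a subgroup $V$,
depending only on $Z$, such that
\[
 H(A\bmod V\mid Z)\le C_mI(A;B),\qquad
 \EE\log|V|\le H(A\mid Z)+C_mI(A;B).
\]
\end{lemma}
\begin{proof}
For any $X$ and any subgroup $V$, with $U_V$ independent of $X$,
\[
 H(X-U_V)=\log|V|+H(X\bmod V)\ge\max\{H(X),\log|V|\}.
\]
Hence both $|H(X)-\log|V||$ and $H(X\bmod V)$ are at most $2\dist[X;U_V]$.
Apply \eqref{eq:PFR} to the conditional laws of $A$ and $B$ given $Z=z$, and
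average using \eqref{eq:BSG}, whose right-hand side is $3I(A;B)$.
\end{proof}

The next lemma covers a random subgroup at a cost comparable to the entropy of
just one of its elements.

\begin{lemma}[Covering a random subgroup]\label{lem:cover}
Let $U$ be a random subgroup of $G$, and, given $U$, let $u$ be uniform on $U$.
One can couple $U$ with a random subgroup $W\supseteq U$ such that
\[
 H(W)+\EE\log|W|\le C_mH(u).
\]
\end{lemma}
\begin{proof}
A \emph{fresh sample} is an element of $U$ which, given $U$, is uniform and
independent of all earlier samples. We construct random variables $O_t$, each
determined by finitely many samples, and subgroups $W_0\subseteq W_1\subseteq\cdots$,
with $W_t$ determined by $O_t$. Start with $O_0$ constant and $W_0=0$. For a
fresh sample $u$, put
\[
 h_t=H(u\bmod W_t\mid O_t).
\]

Let $T$ be a large integer depending only on $m$. Given $O_t$, let
$v_1,v_2,\ldots$ be fresh samples reduced modulo $W_t$. By exchangeability,
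the numbers $a_i=H(v_{i+1}\mid O_t,v_1,\ldots,v_i)$ are nonincreasing, and
$a_0=h_t$. Choose $i<T$ with $a_i-a_{i+1}\le h_t/T$, and set
\[
 O'=(O_t,v_1,\ldots,v_i),\qquad Z=v_{i+1},\qquad A=v_{i+2},\qquad B=Z-A.
\]
Given $(U,O')$, each of $(A,B)$ and $(A,Z)$ is a pair of independent uniform
elements of $(U+W_t)/W_t$. Thus the two pairs have the same law given $O'$.
In particular, $A,B,Z$ have the same law given $O'$, and
\[
 I(A;B\mid O')=I(A;Z\mid O')=a_i-a_{i+1}\le h_t/T.
\]
For each value of $O'$, apply Lemma~\ref{lem:triple} in $G/W_t$. Let $W_{t+1}$
be the preimage of the resulting subgroup, and put $O_{t+1}=(O',Z)$. If $T$ is
large enough, then
\[
 h_{t+1}\le h_t/2,\qquad \EE\log|W_{t+1}/W_t|\le2h_t,\qquad
 H(O_{t+1})\le H(O_t)+Th_t.
\]
It follows that $\EE\log|W_t|\le4h_0$ and $H(W_t)\le2Th_0$ for every $t$.

Since $G$ is finite, the sequence $W_t$ stabilizes, and its limit $W$ satisfies
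the same two bounds. Finally,
\[
 \EE\log|(U+W_t)/W_t|=H(u\bmod W_t\mid U,O_t)\le h_t\longrightarrow0,
\]
so $U\subseteq W$ almost surely.
\end{proof}

\begin{corollary}[A small subgroup of large measure]\label{cor:subgroup}
Let $\nu$ be a probability measure on $G$, and let $y=(y_1,\ldots,y_k)$ be a
random element of $G^k$ with $\kappa=\KL(y\|\nu^{\otimes k})<\infty$. Put
$u=\sum_ic_iy_i$, where the $c_i$ are uniform in $\{0,\ldots,m-1\}$ and are
independent of each other and of $y$. Some subgroup $W\le G$ satisfies
\[
 \log|W|+k\log\frac1{\nu(W)}\le\kappa+C_mH(u).
\]
\end{corollary}
\begin{proof}
Given $y$, the element $u$ is uniform on $U=\langle y_1,\ldots,y_k\rangle$.
Take the random subgroup $W\supseteq U$ from Lemma~\ref{lem:cover}. The law of
$y$ given $W$ is supported on $W^k$, so its relative entropy with respect to
$\nu^{\otimes k}$ is at least $k\log(1/\nu(W))$. The mean of this relative
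entropy is $\kappa+I(y;W)\le\kappa+H(W)$. The required inequality thus holds on
average, and hence for some value of $W$.
\end{proof}

\section{Counting large Fourier coefficients}\label{sec:fourier}
Write $\chi_m(a)=\exp(2\pi ia/m)$ for $a\in\Z/m\Z$. If a probability measure on
$G=(\Z/m\Z)^d$ is supported on a subgroup $W$, then it has at least $|G/W|$
Fourier coefficients equal to one. The following is an approximate converse.

\begin{theorem}[Size of the large spectrum]\label{thm:spectrum}
For every $m\ge2$ and $\delta>0$ there is $C=C(m,\delta)$ such that the
following holds. Let $\nu$ be a probability measure on $G=(\Z/m\Z)^d$, let
$\phi:G\to\C$ satisfy $|\phi|\le1$, and let $0<\beta\le1/2$. Put
\[
 \cS=\Bigl\{g\in G:\Bigl|\sum_x\nu(x)\phi(x)\chi_m(g\cdot x)\Bigr|\ge\beta\Bigr\}.
\]
Then there is a subgroup $W\le G$ with
\begin{equation}\label{eq:spectrum}
 \nu(W)\ge\beta^C,\qquad |\cS|\le m\,e^{\delta d}\,|G/W|.
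\end{equation}
\end{theorem}

The proof uses the inequality
\begin{equation}\label{eq:collision}
 -\log\sum_xq(x)^2\le H(Y)+2\KL(Y\|q),
\end{equation}
valid for any probability measure $q$ and random variable $Y$ on the same finite
set. Indeed, if $Y$ has law $q'$, the right-hand side equals
$-\EE\log(q(Y)^2/q'(Y))$, and Jensen's inequality applies.

\subsection{Selecting a scale}
\begin{proof}[Proof of Theorem~\ref{thm:spectrum}]
We may assume that $\delta\le1$ and $\cS\ne\varnothing$. Put
$\Delta=\log(|G|/|\cS|)$. Let $\sigma(x)=(\nu(x)+\nu(-x))/2$, and note that
$\sigma$ and $\nu$ agree on subgroups. For even $k$, set
$h(k)=-\log\sigma^{*k}(0)$. The Fourier coefficients of $\sigma$ are real, and
$\sigma^{*k}(0)$ is the mean of their $k$-th powers. Thus $h$ is nondecreasing
on even integers, with values in $[0,d\log m]$.

Average the $k$-th power of the modulus in the definition of $\cS$ over
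$g\in G$. By orthogonality, for independent $x_i$ with law $\nu$,
\[
 e^{-\Delta}\beta^k\le\PP(x_1+\cdots+x_{k/2}=x_{k/2+1}+\cdots+x_k)
 \le2^k\sigma^{*k}(0).
\]
Therefore
\begin{equation}\label{eq:hupper}
 h(k)\le\Delta+k\log(2/\beta).
\end{equation}

Let $\eta>0$ be small in terms of $m$ and $\delta$, and put
$T=\lceil\eta^{-1}\log m\rceil$. Let $k_0\ge0$ be the largest even integer with
$2^{T+1}k_0\log(2/\beta)\le\eta d$. If $k_0=0$, then
$d=O_{m,\delta}(\log(1/\beta))$. In this case let $W$ be generated by a point of
largest mass. Then $\nu(W)\ge m^{-d}$ and $|W|\le m$, which gives
\eqref{eq:spectrum}.

Suppose now that $k_0\ge2$. By the pigeonhole principle, some
$k\in\{k_0,2k_0,\ldots,2^{T-1}k_0\}$ satisfies $h(4k)-h(2k)\le\eta d$. For this
$k$, monotonicity and \eqref{eq:hupper} give
\begin{equation}\label{eq:scale}
 h(3k)-h(2k)\le\eta d,\qquad h(3k)\le\Delta+\eta d,\qquad
 \frac{\eta d}{2^{T+3}\log(1/\beta)}\le k\le\eta d.
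\end{equation}

\subsection*{A subgroup that captures the return probability}
Put $q=\sigma^{*k}$. Let $A,B,B'$ be independent with law $q$, conditioned on
$A+B+B'=0$, and set $Z=A+B=-B'$. The conditioned triple is exchangeable, and its
relative entropy with respect to $q^{\otimes3}$ is $h(3k)$. Its entropy is
$H(A,B)=2H(A)-I(A;B)$, so
\begin{equation}\label{eq:tripleKL}
 h(3k)=3\KL(A\|q)+H(A)+I(A;B).
\end{equation}
Since $q$ is symmetric, $\sum_xq(x)^2=e^{-h(2k)}$. Subtracting
\eqref{eq:collision} from \eqref{eq:tripleKL} yields
\begin{equation}\label{eq:nearindep}
 \KL(A\|q)+I(A;B)\le h(3k)-h(2k)\le\eta d.
\end{equation}
Also $H(A)\le h(3k)\le\Delta+\eta d$. Lemma~\ref{lem:triple} now gives a subgroup
$V=V(Z)$ such that
\begin{equation}\label{eq:V}
 \EE\log|V|\le\Delta+C_m\eta d,\qquad H(A\bmod V\mid Z)\le C_m\eta d.
\end{equation}

Define $\kappa(V)=-\log\sigma^{*2k}(V)$. For each $z$, apply
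\eqref{eq:collision} in $G/V(z)$ to the law of $A$ given $Z=z$. Relative entropy
does not increase under passage to a quotient, and the mean relative entropy of
these conditional laws with respect to $q$ is $\KL(A\|q)+I(A;Z)$. By
exchangeability, $I(A;Z)=I(A;B)$. Hence \eqref{eq:nearindep} and \eqref{eq:V}
imply
\begin{equation}\label{eq:kappa}
 \EE\kappa(V)\le C_m\eta d.
\end{equation}

\subsection*{Capturing a single step}
Fix a value of $V$, and write $\kappa=\kappa(V)$. Let $y_1,\ldots,y_{2k}\in G/V$
be independent samples from the image of $\sigma$, conditioned to have sum zero.
The relative entropy of $y=(y_i)$ with respect to the unconditioned product law
is $\kappa$. For every $J\subseteq[2k]$, the sum $\sum_{i\in J}y_i$ is determined
both by $y_J$ and by $y_{J^c}$. Consequently,
\[
 H\Bigl(\sum_{i\in J}y_i\Bigr)\le I(y_J;y_{J^c})\le\kappa.
\]
For fixed $c_i\in\{0,\ldots,m-1\}$, the element $\sum_ic_iy_i$ is the sum of the
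$m-1$ subset sums indexed by $\{i:c_i\ge a\}$, $1\le a<m$. With uniform
coefficients, its entropy is therefore at most $2k\log m+(m-1)\kappa$.
Corollary~\ref{cor:subgroup}, applied in $G/V$, gives a subgroup $W\supseteq V$
with
\[
 \log|W/V|+2k\log\frac1{\nu(W)}\le C_m(\kappa+k).
\]

Average over $Z$ and use \eqref{eq:scale}, \eqref{eq:V}, and \eqref{eq:kappa}.
For some value of $Z$,
\[
 \log|W|+2k\log\frac1{\nu(W)}\le\Delta+C_m\eta d.
\]
The constant here does not depend on $\eta$, so we may choose $\eta$ with
$C_m\eta\le\delta$. Then $|W|\le e^{\delta d}|G|/|\cS|$. Moreover,
$2k\log(1/\nu(W))\le d(\log m+1)$, and the lower bound for $k$ in
\eqref{eq:scale} gives $\nu(W)\ge\beta^C$.
\end{proof}

\section{Normals modulo a fixed prime power}\label{sec:normals}
Fix $m=p^j$ and put $G=(\Z/m\Z)^d$. Throughout this section, $d\ge K$ and $\mu$
is an $L$-spread law on $\Z_p^d$, with $L=K\log d$. We use the same letter for
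its images in $G$ and $\F_p^d$. Define
\[
 \widehat\mu(g)=\int\chi_m(g\cdot x)\,d\mu(x),\qquad
 \Spec_m(\mu)=\{g\in G:|\widehat\mu(g)|\ge d^{-2}\}.
\]

We need two facts about subgroups of $G$. Lifts of a basis of $\bar W$ generate
a free $\Z/m\Z$-module, so every subgroup $W$ satisfies
\begin{equation}\label{eq:lift}
 |W|\ge m^{\dim\bar W}.
\end{equation}
Next, the $p$-torsion of a subgroup $V$ has the form $p^{j-1}V_0$, where
$V_0\subseteq\F_p^d$ is a subspace of dimension at least $\log_m|V|$. If $x$ is
orthogonal to $V$, then $\bar x$ is orthogonal to $V_0$. Hence
\begin{equation}\label{eq:perp}
 \mu(V^\perp)\le\exp\left(-\frac{L\log_m|V|}{d}\right).
\end{equation}
For a nonzero $g\in G$, the same argument gives
\begin{equation}\label{eq:onenormal}
 \mu(g\cdot x=0)\le e^{-L/d}.
\end{equation}

\begin{proposition}[Counting concentrated normals]\label{prop:count}
Let $\delta>0$. If $K$ is sufficiently large in terms of $m$ and $\delta$, then
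\begin{equation}\label{eq:speccount}
 |\Spec_m(\mu)|\le e^{\delta d}.
\end{equation}
Moreover, for $0\le t\le1/10$, the set
$\cN(t)=\{g\in G:\mu(g\cdot x=0)\ge e^{-t}\}$ satisfies
\begin{equation}\label{eq:sparsecount}
 |\cN(t)|\le e^{\delta td}.
\end{equation}
\end{proposition}
\begin{proof}
Apply Theorem~\ref{thm:spectrum} with $\phi=1$, $\beta=d^{-2}$, and $\delta/2$ in
place of $\delta$. The resulting subgroup has $\mu(W)\ge d^{-2C}$. By
\eqref{eq:spread}, $\codim\bar W\le2Cd/K$, so $|G/W|\le m^{2Cd/K}$ by
\eqref{eq:lift}. This proves \eqref{eq:speccount} for large $K$.

If $t<L/d$, then $\cN(t)=\{0\}$ by \eqref{eq:onenormal}. Assume that
$L/d\le t\le1/10$, and write $\cN=\cN(t)$. Let $\eta>0$ be small in terms of $m$
and $\delta$, and take $K$ so large that \eqref{eq:speccount} holds with $\eta$
in place of $\delta$. Put $k=\lfloor1/(5t)\rfloor\ge1/(10t)$. Any integer
combination $u$ of $k$ elements of $\cN$ has $\mu(u\cdot x\ne0)\le kt\le1/5$,
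and so $|\widehat\mu(u)|\ge3/5$. A random combination of this kind therefore has
entropy at most $\eta d$. Apply Corollary~\ref{cor:subgroup} to $k$ independent
uniform elements of $\cN$, with $\kappa=0$. We obtain a subgroup $V$ with
\begin{equation}\label{eq:NV}
 \log|V|\le C_m\eta d,\qquad |\cN|\le e^{C_m\eta td}\,|\cN\cap V|.
\end{equation}

We count $\cN\cap V$ by sampling zeros. For a sequence $x_1,x_2,\ldots$, put
\[
 V_i=\{v\in V:v\cdot x_1=\cdots=v\cdot x_i=0\},\qquad a_0=\frac{2jtd}{L}.
\]
Fix $g\in\cN\cap V$, and first draw the $x_i$ independently from $\mu$
conditioned on $g\cdot x=0$. If $|V_i|=p^a$ with $a\ge a_0$, then by
\eqref{eq:perp} the conditional probability that $V_{i+1}=V_i$ is at most
\[
 \exp\left(t-\frac{La}{jd}\right)\le\exp\left(-\frac{La}{2jd}\right).
\]
The expected time spent at size $p^a$ is thus at most $1+2jd/(La)$. Summing over
$1\le a\le\log_p|V|$ bounds the expected time until $|V_i|<p^{a_0}$ by
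\[
 \log_p|V|+\frac{2jd}{L}\bigl(1+\log(jd)\bigr)\le C_m\eta d,
\]
provided that $K$ is large. By Markov's inequality there is an integer
$R\le C_m\eta d$, independent of $g$, such that $|V_R|<p^{a_0}$ with probability
at least $1/2$.

Now draw $x_1,\ldots,x_R$ independently from $\mu$ itself. For each
$g\in\cN\cap V$, we have shown that
\[
 \PP(g\in V_R,\ |V_R|<p^{a_0})\ge\tfrac12e^{-tR}.
\]
The sum of these probabilities over $g$ is at most $p^{a_0}$. Together with
\eqref{eq:NV}, this gives
\[
 \log|\cN|\le\log2+td\left(C_m\eta+\frac{2\log m}{L}\right).
\]
Since $td\ge L$, the right-hand side is at most $\delta td$ when $\eta$ is small
and $K$ is large.
\end{proof}

For a tuple $\bg=(g_1,\ldots,g_r)\in G^r$, write
$\alpha(\bg)=\mu(g_1\cdot x=\cdots=g_r\cdot x=0)$.

\begin{corollary}[Union bound for a small family]\label{cor:family}
Let $r\ge1$ and $0<\eps\le1/2$, and let $K$ be sufficiently large in terms of
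$m,r,\eps$. If $\cF\subseteq G$ has at most $e^{\eps d/(20r)}$ elements, then
for every $\lambda>0$,
\[
 \sum_{\substack{\bg\in\cF^r\\ \alpha(\bg)\le e^{-\lambda/d}}}
 \alpha(\bg)^{d-r}\le2e^{-(1-\eps)\lambda}.
\]
\end{corollary}
\begin{proof}
For every $t\ge0$, at most $e^{\eps td/2}$ tuples in $\cF^r$ satisfy
$\alpha(\bg)\ge e^{-t}$. For $t\le1/10$ this follows from
\eqref{eq:sparsecount}, since every member of such a tuple is in $\cN(t)$. For
larger $t$ it follows from the bound on $|\cF|$. As $d-r-\eps d/2\ge(1-\eps)d$,
the sum is at most
\[
 \int_{\lambda/d}^\infty(d-r)e^{-(d-r)t}e^{\eps td/2}\,dt
 \le2e^{-(1-\eps)\lambda}.\qedhere
\]
\end{proof}

\section{The sharp exponent}\label{sec:rank}
\subsection{The level of a $p$-adic normal}
We work under the hypotheses of Theorem~\ref{thm:two}, and may assume that
$\eps\le1/2$. Let $\mu_i$ be the law of $X_i$, and put $\mu=d^{-1}\sum_i\mu_i$.
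Then $\mu$ is $(K\log d)$-spread and satisfies \eqref{eq:large} and
\eqref{eq:small}. Some point of $\F_p^d$ has mass at least $p^{-d}$, so
\eqref{eq:small} implies $\Lambda\le d\log p$. Set
\[
 \ell=\left\lfloor\frac{(1-\eps/2)\Lambda}{\log p}\right\rfloor\le d,
\]
and fix an integer $j=j(p,r,\eps)\ge1$ with
\begin{equation}\label{eq:j}
 2e\,p^{1+r-\eps j}\le p^{-2r-1}.
\end{equation}

A vector $f\in\Z_p^d$ is \emph{primitive} if $\bar f\ne0$. For such $f$ and
$k\ge0$, define
\[
 \alpha_k(f)=\mu(f\cdot x\equiv0\bmod p^k),\qquad b_k(f)=p^k\alpha_k(f).
\]
Thus $b_0=1$, and orthogonality gives, for $k\ge1$,
\begin{equation}\label{eq:increment}
 b_k(f)-b_{k-1}(f)=\sum_{\theta\in(\Z/p^k\Z)^\times}
 \int\chi_{p^k}(\theta f\cdot x)\,d\mu(x).
\end{equation}
The \emph{level} of $f$ is the least $k\ge1$ for which
$b_k(f)-b_{k-1}(f)>1/d$, and is infinite if there is no such $k$. Whether $f$
has level $k$ depends only on $f$ modulo $p^k$. Clearly,
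\begin{equation}\label{eq:before}
 \alpha_k(f)\le2p^{-k}\qquad\text{if $k\le d$ and the level of $f$ exceeds $k$}.
\end{equation}

\begin{lemma}[Early levels]\label{lem:early}
Let $\delta>0$, and let $K$ be sufficiently large. The primitive vectors of
level at most $j$ have at most $e^{\delta d}$ distinct reductions modulo $p$.
\end{lemma}
\begin{proof}
If $f$ has level $k\le j$, some term of \eqref{eq:increment} has modulus at
least $1/(dp^j)\ge d^{-2}$. For the corresponding unit $\theta$, the vector
$g=p^{j-k}\theta f$ belongs to $\Spec_{p^j}(\mu)$. The data $g$, $k$, and
$\bar\theta$ determine $\bar f$. There are therefore at most
$jp\,|\Spec_{p^j}(\mu)|$ reductions, and \eqref{eq:speccount} applies.
\end{proof}

\begin{lemma}[Late levels]\label{lem:late}
If $K$ is sufficiently large and $j<k\le\ell$, then
\begin{equation}\label{eq:late}
 \sum_f\alpha_k(f)^{d-r}\le p^{-2rd},
\end{equation}
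where the sum is over the classes modulo $p^k$ of primitive vectors of level $k$.
\end{lemma}
\begin{proof}
Choose a representative $f_0$ for each class modulo $p^{k-j}$. Every class
modulo $p^k$ can be written uniquely as $f=f_0+p^{k-j}g$ with
$g\in G=(\Z/p^j\Z)^d$. Fix an $f_0$ for which at least one such $f$ has level
$k$, and put
\[
 E=\{x:f_0\cdot x\equiv0\bmod p^{k-j}\}.
\]
For that $f$ we have $\mu(E)=\alpha_{k-j}(f)\ge\alpha_k(f)$ and $b_k(f)>1/d$.
Using also \eqref{eq:before}, we find
\begin{equation}\label{eq:E}
 d^{-1}p^{-k}\le\mu(E)\le2p^{j-k}.
\end{equation}
Let $\nu$ be $\mu$ conditioned on $E$.

Let $f=f_0+p^{k-j}g$ be any class of level $k$. In \eqref{eq:increment}, write
$\theta=\theta_0+p^j\theta_1$, where $0<\theta_0<p^j$ is prime to $p$ and
$0\le\theta_1<p^{k-j}$. Summing first over $\theta_1$ gives
\[
 \frac1d<p^{k-j}\mu(E)\sum_{\theta_0}
 \int\chi_{p^k}(\theta_0f_0\cdot x)\,\chi_{p^j}(\theta_0g\cdot x)\,d\nu(x).
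\]
By \eqref{eq:E}, one of the integrals has modulus at least
$1/(2dp^j)\ge d^{-2}$.

Fix $\theta_0$, and let $\phi$ be the conditional expectation under $\nu$ of
$\chi_{p^k}(\theta_0f_0\cdot x)$ given $x$ modulo $p^j$. This function does not
depend on $g$. Apply Theorem~\ref{thm:spectrum} to $\phi$ and the image of $\nu$
in $G$, with $m=p^j$, $\delta=1$, and $\beta=d^{-2}$. It shows that at most
$p^je^d|G/W|$ vectors $g$ make the integral this large, where
$\nu(W)\ge d^{-2C}$ and $C=C(p^j,1)$. By \eqref{eq:E},
\[
 \mu(\bar W)\ge\mu(E)\nu(W)\ge d^{-2C-1}p^{-\ell}
 \ge d^{-2C-1}e^{-(1-\eps/2)\Lambda}>e^{-\Lambda},
\]
provided that $\eps K/2>2C+1$. Hypothesis \eqref{eq:small} now forces
$\dim\bar W>\eps d$, and \eqref{eq:lift} gives $|G/W|\le p^{(1-\eps)jd}$.

There are at most $p^{(k-j)d}$ choices of $f_0$ and $p^j$ choices of $\theta_0$.
Hence there are at most $p^{2j}e^dp^{kd-\eps jd}$ classes of level $k$. Each has
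$\alpha_k(f)\le\alpha_{k-1}(f)\le2p^{1-k}$ by \eqref{eq:before}. Since $k\le d$,
the sum in \eqref{eq:late} is at most
\[
 p^{2j}e^dp^{kd-\eps jd}\,(2p)^dp^{-k(d-r)}
 \le p^{2j}\bigl(2e\,p^{1+r-\eps j}\bigr)^d.
\]
For $d\ge2j$, this is at most $p^{-2rd}$ by \eqref{eq:j}.
\end{proof}

\subsection{The rank bound}
\begin{proof}[Proof of Theorem~\ref{thm:two}]
If $\corank M\ge r$, there is a set $J\subseteq[d]$ of size $r$ such that every
row indexed by $J$ lies in the $\Q_p$-span of the other $d-r$ rows. Fix $J$, and
call this event $\mathcal E_J$. The annihilator in $\Z_p^d$ of the rows outside
$J$ is a direct summand of rank at least $r$. By Gaussian elimination, select
from it vectors $f_1,\ldots,f_r$ that are linearly independent modulo $p$ and
depend only on those rows. On $\mathcal E_J$, they annihilate every row.

For any Borel set $E\subseteq\Z_p^d$, the inequality of arithmetic and geometric
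means gives
\begin{equation}\label{eq:AMGM}
 \prod_{i\notin J}\mu_i(E)\le\left(\frac{d\,\mu(E)}{d-r}\right)^{d-r}
 \le e^r\mu(E)^{d-r}.
\end{equation}
We distinguish three cases, according to the levels of $f_1,\ldots,f_r$.

Suppose first that some $f_a$ has level greater than $\ell$. Condition on the
rows outside $J$. Since $\mu_i\le d\mu$, equation \eqref{eq:before} shows that
each row in $J$ is orthogonal to $f_a$ with probability at most $2dp^{-\ell}$.
This case contributes at most
\[
 (2dp^{-\ell})^r\le(2dp)^re^{-(1-\eps/2)r\Lambda}
\]
to $\PP(\mathcal E_J)$.

Suppose next that some $f_a$ has level $k$ with $j<k\le\ell$. Its class modulo
$p^k$ annihilates the rows outside $J$. By \eqref{eq:AMGM} and
Lemma~\ref{lem:late}, this has probability at most
$e^r\ell p^{-2rd}\le e^rd\,e^{-r\Lambda}$.

In the remaining case, all the $f_a$ have level at most $j$. By
Lemma~\ref{lem:early}, their reductions lie in a deterministic family
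$\cF\subseteq\F_p^d$ of size at most $e^{\eps d/(40r)}$. The tuple
$\bg=(\bar f_1,\ldots,\bar f_r)$ is linearly independent, so
$\alpha(\bg)\le e^{-r\Lambda/d}$ by \eqref{eq:large}. Apply \eqref{eq:AMGM} and
Corollary~\ref{cor:family}, with $m=p$, $\lambda=r\Lambda$, and $\eps/2$ in
place of $\eps$. This case has probability at most
$2e^re^{-(1-\eps/2)r\Lambda}$.

Summing over the at most $d^r$ sets $J$, we obtain
\[
 \PP(\corank M\ge r)=O_{p,r}\bigl(d^{2r}e^{-(1-\eps/2)r\Lambda}\bigr).
\]
Since $\Lambda\ge K\log d$, this is at most $e^{-(1-\eps)r\Lambda}$ for large $K$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Assume that $\eps\le1/2$. An $L$-spread vector satisfies \eqref{eq:large} and
\eqref{eq:small} with $\Lambda=(1-\eps)L$. After doubling $K$,
Theorem~\ref{thm:two} gives the bound $e^{-(1-\eps)^2rL}$. Replace $\eps$ by
$\eps/2$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:alphabet}]
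Cassels~\cite{Cassels} proved that, given finitely many nonzero elements of a
finitely generated extension of $\Q$, the extension embeds in $\Q_p$ for
infinitely many primes $p$ in such a way that these elements become units. Apply
this to $\Q(S)$ and the nonzero elements of $S\cup(S-S)$. For a prime $p$
depending only on $S$, we may then regard $S$ as a subset of $\Z_p$ whose
elements are distinct modulo $p$. The rank of $M$ is unchanged.

Let $W\subseteq\F_p^d$ have codimension $c$, and put its equations in echelon
form. Membership in $W$ then prescribes each of $c$ coordinates as a function of
the earlier coordinates. Revealing the entries of a row in order gives Odlyzko's
bound $\PP(\bar X_i\in W)\le\rho^c$. The rows are therefore $L$-spread with
$L=d\log(1/\rho)\ge(1-\rho)d$, and Theorem~\ref{thm:main} applies with
arbitrarily small $\eps$.
\end{proof}

\begin{remark}[Characteristic zero]
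The analogue of Theorem~\ref{thm:main} over $\F_p[[t]]$ is false, because a
uniform matrix over $\F_p$ is singular with probability bounded away from zero.
The argument breaks down at \eqref{eq:lift}. Theorem~\ref{thm:spectrum}
produces an additive subgroup, and every additive subgroup of $(\Z/p^j\Z)^d$ is a
submodule. A subgroup that is large modulo $p$ is thus large in each of the $j$
digits, and this is the source of the factor $p^{-\eps jd}$ in
Lemma~\ref{lem:late}. No such statement holds for $(\F_p[t]/t^j)^d$.
\end{remark}

\section{Cokernels}\label{sec:cok}
\begin{proof}[Proof of Theorem~\ref{thm:cok}]
Let $\Gamma=\Z_p^d/\langle X_1,\ldots,X_{d+s}\rangle$. By Wood's moment
theorem~\cite[Section~3]{Wood}, the law \eqref{eq:CL} follows if, for every
nontrivial finite abelian $p$-group $A$, the expected number of surjections
$\Gamma\to A$ tends to $|A|^{-s}$.

Fix $A$, let $m$ be its exponent, and put $G=(\Z/m\Z)^d$. Identify both groups
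with their duals. Surjections $\Gamma\to A$ then correspond to injective
homomorphisms $\psi:A\to G$ whose image is orthogonal to every $X_i$. Let
$\mu_i$ be the law of $X_i$, and for a subgroup $B\le A$ write
\[
 \alpha_i(\psi,B)=\mu_i\bigl(\psi(B)^\perp\bigr)
 =\frac1{|B|}\sum_{a\in B}\widehat\mu_i(\psi(a)).
\]
We must estimate $\sum_\psi\prod_{i\le d+s}\alpha_i(\psi,A)$, where the sum is
over injective $\psi$.

Let $\cF=\bigcup_i\Spec_m(\mu_i)$. This set contains zero, and
$|\cF|=e^{o(d)}$ by \eqref{eq:speccount}. For any homomorphism $\psi:A\to G$,
let $B=B(\psi)$ be the subgroup generated by $\psi^{-1}(\cF)$. Then
\begin{equation}\label{eq:cokapprox}
 \left|\alpha_i(\psi,A)-\frac{|B|}{|A|}\alpha_i(\psi,B)\right|\le d^{-2}.
\end{equation}
A homomorphism from a subgroup $B$ to $G$ has at most $|A/B|^d$ extensions to
$A$. Hence at most $|A||\cF|(|A|/p)^d=o(|A|^d)$ of the $|A|^d$ homomorphisms have
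$B(\psi)\ne0$. All the others are injective. By \eqref{eq:cokapprox}, their total
contribution is
\[
 (1-o(1))|A|^d\bigl(|A|^{-1}+O(d^{-2})\bigr)^{d+s}=|A|^{-s}+o(1).
\]

It remains to treat injective $\psi$ with $B=B(\psi)\ne0$. Choose nonzero
generators $a_1,\ldots,a_r$ of $B$ from $\psi^{-1}(\cF)$; there are $O_A(1)$
possible lists. Fix one, and put
$\bg=(\psi(a_1),\ldots,\psi(a_r))\in(\cF\setminus\{0\})^r$. Each $\bg$ arises
from at most $|A/B|^d$ maps $\psi$. Retain only the first $d$ rows, and define
$\alpha(\bg)$ using $\mu=d^{-1}\sum_{i\le d}\mu_i$. By \eqref{eq:cokapprox} and
the inequality of the means, the contribution of this list is at most
\[
 \sum_{\bg\in(\cF\setminus\{0\})^r}\bigl(\alpha(\bg)+|A|d^{-2}\bigr)^d.
\]
The terms with $\alpha(\bg)\le1/2$ have sum at most $|\cF|^r(2/3)^d=o(1)$. For
large $d$, every other term is at most $2\alpha(\bg)^d$. Since
$\alpha(\bg)\le e^{-L/d}$ by \eqref{eq:onenormal}, Corollary~\ref{cor:family}
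bounds the sum of these terms by $4e^{-L/2}=o(1)$.
\end{proof}

\section{Tensor powers of permutation matrices}\label{sec:perm}
Fix $k\ge1$ and a prime $p$. Choose a basis of $\cV_{n,k}$, and let
$Y_\pi\in\Z^d$ be the coordinate vector of $P_\pi^{\otimes k}$. For a subspace
$W\subseteq\F_p^d$, write $\mu(W)=\PP(\bar Y_\pi\in W)$, with $\pi$ uniform.
Throughout, $n$ is sufficiently large in terms of $k$.

A \emph{matching} is a set of matrix positions in distinct rows and distinct
columns. There are $N_i=\binom ni^2i!$ matchings of size $i$. To a matching $Q$
we associate the monomial $x_Q=\prod_{(a,b)\in Q}x_{ab}$, evaluated at the
entries of $P_\pi$. The integer span of the entries of $P_\pi^{\otimes k}$, as
functions of $\pi$, is the span of the $x_Q$ with $|Q|\le k$. In particular,
\begin{equation}\label{eq:dim}
 (n-1)^2+1\le d\le\sum_{i\le k}N_i=(1+O_k(n^{-2}))N_k.
\end{equation}

\subsection{Subspaces of small codimension}
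The following argument extends the pair-swapping proof
of~\cite[Lemma~3.1]{Jiang} to higher differences.

\begin{lemma}\label{lem:swap}
There is $0<c_k\le1$ such that every subspace $W$ of codimension $\gamma d$
satisfies $\mu(W)\le1-c_k\min\{1,\gamma n\}$.
\end{lemma}
\begin{proof}
Assume that $\gamma>0$. For $\pi\in S_n$ and disjoint transpositions
$\tau_1,\ldots,\tau_i$, define a \emph{difference of order $i$} by
\[
 \sum_{\omega\in\{0,1\}^i}(-1)^{\omega_1+\cdots+\omega_i}\,
 \bar Y_{\pi\tau_1^{\omega_1}\cdots\tau_i^{\omega_i}}.
\]
Every entry of $P_\pi^{\otimes k}$ depends on at most $k$ values of $\pi$, so
all differences of order $k+1$ vanish. Let $R_i\subseteq W^\perp$ consist of the
functionals annihilating all differences of order $i+1$. Then
$0=R_{-1}\subseteq R_0\subseteq\cdots\subseteq R_k=W^\perp$. Choose $i\ge0$ with
$\dim(R_i/R_{i-1})\ge\gamma d/(k+1)$. If $i=0$, some functional in $W^\perp$ is
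a nonzero constant on the $\bar Y_\pi$, and $\mu(W)=0$. We therefore assume that
$i\ge1$.

Call a difference of order $i$ \emph{detected} if $R_i$ does not annihilate it.
The undetected differences lie in a subspace of codimension
$\dim(R_i/R_{i-1})$ in the span of all differences of order $i$. Thus any basis
of this span consisting of differences has at least that many detected members.
The group $S_n\times S_n$ acts linearly on $\F_p^d$ and permutes the differences
transitively. Averaging over the translates of one such basis shows that a
uniformly random difference is detected with probability $q\ge\gamma/(k+1)$.
Since $R_i$ annihilates differences of order $i+1$, detection depends only on
the transpositions and on the values of $\pi$ at the $2i$ points they move.

Choose a uniform $\pi$ and, independently, $b=\lfloor n/(2k)\rfloor$ random
groups of $i$ transpositions, all disjoint. Let $T$ count the groups whose
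differences at $\pi$ are detected. The data of two groups, consisting of their
points and the images of those points, are distributed as two independent copies
conditioned on disjointness. This condition has probability at least $1/2$.
Hence $\EE T=bq$ and $\EE T^2\le bq+2b^2q^2$, so
\[
 \PP(T>0)\ge\tfrac13\min\{1,bq\}.
\]
Consider the $2^{bi}$ permutations obtained from $\pi$ by applying subsets of
the chosen transpositions. If $T>0$, some functional in $R_i$ restricts on this
cube to a nonzero multilinear polynomial of degree at most $i$. Such a
polynomial is nonzero on at least a fraction $2^{-i}$ of the cube. A random
point of the random cube is a uniform permutation. Therefore
$1-\mu(W)\ge2^{-k}\PP(T>0)$, which proves the lemma.
\end{proof}

\subsection{Subspaces of large codimension}
Here we count standard monomials, as in the footprint method of~\cite{NieWang}.

\begin{lemma}\label{lem:footprint}
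If $\codim W\ge d/(\log n)^3$, then $\mu(W)\le\exp(-n^{2/3})$. Moreover, there
is $\eps_k>0$ such that $\mu(W)\le e^{-2n}$ whenever $\dim W\le\eps_kd$.
\end{lemma}
\begin{proof}
Let $Z=\{\pi:\bar Y_\pi\in W\}$, and fix a monomial order refining total degree.
A monomial is \emph{standard} if, as an $\F_p$-valued function on $Z$, it is not
a linear combination of smaller monomials. The standard monomials form a basis
of the functions on $Z$, and their divisors are standard. Each is of the form
$x_Q$ for a matching $Q$, which we also call standard. Monomials of degree at
most $k$ are linear functions of $\bar Y_\pi$, so at most $\dim W$ of them are
standard. Thus $|Z|$ is at most the number of matchings all of whose $k$-element
subsets belong to a given family of size at most $\dim W$.

The total number of matchings is
\[
 n!\sum_{a=0}^n\binom na\frac1{a!}\le n!\sum_{a\ge0}\frac{n^a}{(a!)^2}
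 \le n!\,e^{2\sqrt n}.
\]
At most $4^n\lfloor n/2\rfloor!\le e^{-3n}n!$ of them have size less than $n/2$.
For any given size of at least $n/2$, reveal a uniform matching of that size in
random order, in blocks of $k$ positions. Each block is uniform among the
$k$-element matchings that avoid the rows and columns already used.

Suppose that $\codim W=\gamma d$ with $\gamma\ge(\log n)^{-3}$. By
\eqref{eq:dim}, at least $\gamma N_k/2$ matchings of size $k$ are not standard.
During the first $b=\lfloor\gamma n/(8k^2)\rfloor$ blocks, the used rows and
columns meet at most a fraction $2k^2b/n\le\gamma/4$ of all matchings of size
$k$. Each of these blocks is therefore standard with conditional probability at
most $1-\gamma/4$. It follows that
\[
 \mu(W)\le e^{-3n}+e^{2\sqrt n}(1-\gamma/4)^b\le\exp(-n^{2/3}).
\]

Suppose instead that $\dim W\le\eps_kd$. At most $2\eps_kN_k$ matchings of size
$k$ are standard, while at least $5^{-k}N_k$ are available for each of the first
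$\lfloor n/(2k)\rfloor$ blocks. Hence
\[
 \mu(W)\le e^{-3n}+e^{2\sqrt n}(2\cdot5^k\eps_k)^{\lfloor n/(2k)\rfloor},
\]
which is at most $e^{-2n}$ if $\eps_k$ is small enough.
\end{proof}

\subsection{The basis probability}
\begin{proof}[Proof of Theorem~\ref{thm:perm}]
Use Lemma~\ref{lem:swap} for codimension at most $d/(\log n)^3$ and
Lemma~\ref{lem:footprint} for larger codimension. Together they show that
$Y_\pi$ is $L$-spread with $L=(\log n)^2$, for every prime $p$. By
\eqref{eq:dim}, $L/\log d\to\infty$. The assertion about the quotient now
follows from Theorem~\ref{thm:cok}.

For the rank assertions take $p=2$ and $r=1$. By Lemma~\ref{lem:swap}, every
hyperplane has measure at most $e^{-c_kn/d}$. Thus \eqref{eq:large} holds with
$\Lambda=c_kn$, and Lemma~\ref{lem:footprint} gives \eqref{eq:small} for any
$\eps\le\eps_k$. Theorem~\ref{thm:two} yields the bound $e^{-c_kn}$ after $c_k$
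is decreased.

When $k=1$, it follows from~\cite[Lemma~3.1]{Jiang} that, over any field, a
nonzero linear functional of $Y_\pi$ vanishes with probability at most $1-1/n$.
We may therefore take $\Lambda=d/n=n-O(1)$, with arbitrarily small $\eps$. This
gives the upper bound $e^{-(1-o(1))n}$. Conversely, the samples are linearly
dependent if they all avoid a given matrix position, and this has probability
$(1-1/n)^d=e^{-n+O(1)}$.
\end{proof}

\end{document}
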